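# Nearest-Neighbor Likelihoods and the Efficiency of Maximum Likelihood for Hidden Random Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The likelihood of a hierarchical spatial model is an integral over a latent field, and its large-sample behavior has remained largely unknown. Existing arguments need the latent field to be weakly dependent given the data, which can fail even when the latent variables are independent. We remove this requirement by comparing the exact likelihood with a product of likelihoods of separated blocks. For identifiable, rapidly mixing stationary fields on $\mathbb Z^d$ whose scores have the usual order of magnitude, we prove local asymptotic normality, asymptotic normality and efficiency of the exact maximum likelihood estimator, and a Bernstein–von Mises theorem. These hold outside a parameter set that is both null and meager, and an example shows that this set can be nonempty. The results cover hidden Potts models throughout the high-temperature phase. For Poisson and logistic spatial regression, and for the noisy Ising model above its critical temperature, there are no exceptional parameters.

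## 1 Introduction

Spatial data in imaging, ecology and public health often consist of counts, binary outcomes or noisy labels. They are commonly modeled in two stages: a latent random field carries the spatial dependence, and the observations are independent given that field. Hidden Markov random fields (Geman and Geman 1984) and spatial generalized linear mixed models (Diggle et al. 1998) are the main examples. Inference usually proceeds as though the log-likelihood were nearly quadratic and its maximizer nearly normal. With $n$ sites, however, the likelihood is an $n$-dimensional sum or integral, and the classical justification does not apply.

Asymptotic theory is well developed in two situations. In the first, the field is observed directly; see Mardia and Marshall (1984) and Guyon (1995), or Simas and Wallin (2026) for recent fixed-domain results. In the second, the index set is a line. Bickel and Ritov (1996), Bickel et al. (1998) and Douc et al. (2004) treat hidden Markov models by showing that the latent chain, conditioned on the data, forgets its past. This property does not extend to the lattice. Rebeschini and van Handel (2015) show that conditioning can create a phase transition in a field of independent variables.

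Much less is known for hidden fields in two or more dimensions. Comets and Gidas (1992) prove consistency of the maximum likelihood estimator (MLE) for partially observed Gibbs fields, and Younes (1989) studies the limiting Hessian under weak dependence conditions. Composite likelihoods (Heagerty and Lele 1998; Varin et al. 2005) give asymptotically normal estimators that are generally inefficient. Le Cam and Yang (1988) give conditions under which local asymptotic normality survives a loss of information, but these must still be verified for the reduced experiment. To our knowledge, asymptotic normality and efficiency of the exact MLE have remained open when one controls only the dependence in the latent field itself.

We settle this problem using a product of likelihoods of separated blocks, which can be viewed as a simple case of the construction behind the Nearest-Neighbor Gaussian Process of Datta et al. (2016). Following Vecchia (1988) and Stein et al. (2004), they factor the density of a parent process and replace each conditioning set by a small neighbor set in a directed acyclic graph. We also apply this construction to the non-Gaussian law of the observations and show that its score is close to the block score. Its accuracy is usually deduced from a screening effect (e.g., Kang et al. 2024), which is unavailable here. Instead, we show that the mean squared error of the block score is essentially the difference between two Fisher informations per site. This forces the information per site to converge, and hence forces the error to vanish.

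Several ingredients have precedents. Rydén (1994) used likelihoods of blocks for hidden Markov models. Superadditivity of Fisher information is discussed by Kagan and Landsman (1997), and Newman (1980) deduced a central limit theorem from the convergence of block variances. Our passage from local expansions to the global maximizer follows the strategy of Ibragimov and Has'minskii (1981).

The paper proceeds as follows. Section 2 compares the nearest-neighbor and exact scores. Section 3 gives the limit theory for the MLE and the posterior. Section 4 treats hierarchical models, Section 5 exhibits an exceptional parameter, and Section 6 concludes. Proofs are in the appendices.

## 2 Nearest-neighbor likelihoods for stationary fields

### 2.1 The parent process

Let $Y=(Y_s)_{s\in\mathbb Z^d}$ take values in a standard Borel space. Its law $P_\theta$ is stationary, and $\theta$ lies in a closed cube $\Theta\subset\mathbb R^m$. We observe $Y$ on $\Lambda=\Lambda_N=\{1,\dots,N\}^d$ and put $n=N^d$. Lattice distances use the maximum norm, $D_r=[-r,r]^d\cap\mathbb Z^d$, and $\|\cdot\|_q$ is the norm of $L^q(P_\theta)$.

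For finite sets $A$ and $B$, let $\alpha_\theta(A,B)$ be the supremum of $|P_\theta(E\cap F)-P_\theta(E)P_\theta(F)|$ over events $E$ determined by $Y_A$ and $F$ determined by $Y_B$. We assume the following, with constants that do not depend on $\theta$.

**(A1)** For each finite $A$, the vector $Y_A$ has a density $p_\theta(y_A)$ with respect to a fixed $\sigma$-finite measure $\nu_A$. The density is positive and continuously differentiable in $\theta$. Its score is $S_A=S_A(\theta)=\nabla\log p_\theta(Y_A)$.

**(A2)** For every $q<\infty$ and every cube $A$, $\|S_A\|_q\le C_q|A|^{1/2}$.

**(A3)** There is a $\kappa$ such that, for every $k$, every cube $A$ and every finite $B$ disjoint from $A$,
$$\alpha_\theta(A,B)\le C_k(|A||B|)^{\kappa}\operatorname{dist}(A,B)^{-k}.$$

In a hierarchical model, (A2) and (A3) are inherited from the complete data, because marginalization increases neither the moments of a score nor the mixing coefficients. Neither assumption concerns the latent field given the observations.

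### 2.2 Densities on a sparse graph of tiles

Fix an integer $\ell\ge1$ and let $L=\ell+2\lceil\sqrt\ell\rceil\le N$. The cube $\Lambda$ contains a grid of $K=\lfloor N/L\rfloor^d$ disjoint cubes $B_1,\dots,B_K$ of side $L$, which we call tiles. Order them in any way. Let the neighbor set $\mathcal N_i$ be any union, possibly empty, of earlier tiles adjacent to $B_i$. The resulting graph is acyclic, so
$$\tilde p_\theta(y)=\prod_{i=1}^K p_\theta(y_{B_i}\mid y_{\mathcal N_i})\tag{1}$$
is a probability density on the tiled sites. For fixed $\ell$ it has $O(n)$ factors, each involving a bounded number of sites. Its score is
$$\tilde S=\sum_{i=1}^K\big(S_{B_i\cup\mathcal N_i}-S_{\mathcal N_i}\big).$$

We also use a sparser graph. Let the core $\Gamma_i$ be the central cube of side $\ell$ in $B_i$, and condition each core site only on the earlier sites of its own core. This nearest-neighbor density has score
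$$T=\sum_{i=1}^K S_{\Gamma_i}.$$

### 2.3 Approximation of the exact score

Let $J_N(\theta)=E_\theta[S_{\Lambda_N}S_{\Lambda_N}']$ be the Fisher information, and put $j_N=N^{-d}\operatorname{tr}J_N$. The score of a marginal density is a conditional expectation of the full score, so $E_\theta[S_\Lambda'S_{\Gamma_i}]=E_\theta|S_{\Gamma_i}|^2$. Different cores are nearly uncorrelated. Appendix B combines these facts to obtain
$$\frac1nE_\theta|S_\Lambda-T|^2=j_N(\theta)-\frac{K\ell^d}{n}\,j_\ell(\theta)+O(\ell^{-1/2}),\tag{2}$$
uniformly in $N$ and $\theta$. The left side is nonnegative, so the bounded sequence $j_\ell$ is almost increasing. It therefore converges, and then the right side is small.

**Theorem 1.** *Assume (A1)–(A3). For every $\theta\in\Theta$, the limit $\mathcal I(\theta)=\lim_N J_N(\theta)/n$ exists, and $n^{-1/2}S_\Lambda$ converges in law to $\mathrm N(0,\mathcal I(\theta))$. The function $j=\operatorname{tr}\mathcal I$ is bounded and lower semicontinuous, and*
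$$\frac1nE_\theta|S_\Lambda-T|^2\le j(\theta)-j_\ell(\theta)+C\big(\ell^{-1/2}+\ell/N\big),\tag{3}$$
*with $C$ independent of $\theta$, $\ell$ and $N$. For every choice of neighbor sets in (1),*
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\frac1nE_\theta|S_\Lambda-\tilde S|^2=0.\tag{4}$$

Stein et al. (2004) assess a neighbor-based likelihood by its sandwich information, $E[S_\Lambda\tilde S'](E[\tilde S\tilde S'])^{-1}E[\tilde SS_\Lambda']$. When $\mathcal I(\theta)$ is nonsingular, (4) shows that this quantity, per site, approaches the full Fisher information. The tile size needed for a given relative efficiency does not grow with $n$.

## 3 Likelihood and Bayesian inference

Call an interior point $\theta_0$ of $\Theta$ *regular* if it is a Lebesgue point of $j$, that is, if
$$\delta^{-m}\int_{|\theta-\theta_0|\le\delta}|j(\theta)-j(\theta_0)|\,d\theta\to0\qquad\text{as }\delta\to0.$$
Almost every point is regular, by Lebesgue's differentiation theorem. Every interior continuity point of $j$ is regular, and a semicontinuous function is continuous outside a meager set. The exceptional set is therefore both null and meager.

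We add the usual identifiability condition, which involves only finite-dimensional marginals.

**(A4)** $P_\theta\ne P_{\theta_0}$ for $\theta\ne\theta_0$, and $J_N(\theta_0)$ is nonsingular for some $N$.

Write $\mathcal I=\mathcal I(\theta_0)$ and
$$\Delta_n=n^{-1/2}S_\Lambda(\theta_0),\qquad Z_n(u)=\frac{p_{\theta_0+u/\sqrt n}(Y_\Lambda)}{p_{\theta_0}(Y_\Lambda)}.$$
Let $\hat\theta_n$ be any measurable global maximizer over $\Theta$ of the exact likelihood.

**Theorem 2.** *Assume (A1)–(A4) and let $\theta_0$ be regular. Then $\mathcal I$ is positive definite, and the following hold under $P_{\theta_0}$.*

*(a) The model is locally asymptotically normal: uniformly for $u$ in compact sets,*
$$\log Z_n(u)=u'\Delta_n-\tfrac12u'\mathcal Iu+o_P(1).\tag{5}$$

*(b) We have $\sqrt n(\hat\theta_n-\theta_0)=\mathcal I^{-1}\Delta_n+o_P(1)$. This converges to $\mathrm N(0,\mathcal I^{-1})$ in law and in all moments.*

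*(c) If the prior has a bounded density that is continuous and positive at $\theta_0$, the total variation distance between the posterior and $\mathrm N(\hat\theta_n,(n\mathcal I)^{-1})$ tends to zero in probability.*

Parts (a) and (b) imply that the MLE attains the bound in Hájek's convolution theorem. The proof, in Appendices C and D, uses no second derivative of the log-likelihood.

## 4 Hierarchical models

### 4.1 Hidden Markov random fields

Let the latent variables $X_s$ take values in a finite set. Fix a finite window $V\ni0$ and a real potential $\Phi_\theta(x_V)$ that is continuously differentiable in $\theta$. Let $\mu_{\theta,M}$ be the law on $D_M$ proportional to $\exp\sum_s\Phi_\theta(x_{s+V})$, with a fixed configuration outside $D_M$. The sum is over those $s$ for which $s+V$ meets $D_M$.

We assume that $\mu_{\theta,M}$ converges to a stationary law $\mu_\theta$. We also assume that, uniformly in $M$ and $\theta$,
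$$|\operatorname{Cov}_{\mu_{\theta,M}}(F(X_A),G(X_B))|\le C|A||B|e^{-c\operatorname{dist}(A,B)}\tag{6}$$
whenever $A=D_a\subset D_M$, $B\subset D_M$ and $|F|,|G|\le1$.

Given $X\sim\mu_\theta$, the $Y_s$ are independent with densities $f_\theta(y\mid X_{s+V})$. These densities are continuously differentiable in $\theta$, their supports do not depend on $\theta$, and their scores have moments of every order bounded uniformly in $\theta$.

Condition (6) follows from exponential weak spatial mixing on cubes. In particular, it holds for the ferromagnetic Potts model, for any dimension and number of colors, on compact sets of inverse temperatures below the critical value $\beta_c$. Indeed, for $\beta<\beta_c$ the wired random-cluster measure on $D_r$ connects the origin to the boundary with probability at most $e^{-cr}$ (Duminil-Copin et al. 2019). The standard random-cluster coupling bounds the influence of the boundary by such connection probabilities.

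**Theorem 3.** *These models satisfy (A1)–(A3). Hence the conclusions of Theorem 2 hold at almost every $\theta_0$ satisfying (A4).*

*Suppose that $X$ is a ferromagnetic nearest-neighbor Ising field, with or without an external field, whose inverse temperature ranges over a compact subset of $[0,\beta_c)$. If $f_\theta$ is positive and depends on $X$ only through $X_s$, then every interior parameter is regular.*

### 4.2 Spatial generalized linear mixed models

Let $w$ be a centered stationary Gaussian field on $\mathbb Z^d$ with covariance function $c_\theta$, continuously differentiable in $\theta$. Assume that, uniformly in $\theta$, its spectral density is bounded away from zero and
$$|c_\theta(s)|+|\nabla c_\theta(s)|\le C_k(1+|s|)^{-k}\quad\text{for every }k.$$
This includes Matérn fields sampled on the lattice, with variance, range and smoothness all unknown in compact subsets of $(0,\infty)$.

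Let $z_s$ be bounded i.i.d. covariate vectors, independent of $w$, whose law does not depend on $\theta$. Put $\eta_s=z_s'b+w_s$, where $b$ is part of $\theta$. Given $(z,w)$, the responses $U_s$ are independent. They are either Poisson with mean $e^{\eta_s}$, or binomial with a fixed number of trials and log-odds $\eta_s$. In both cases the first-stage log-likelihood is $U_s\eta_s-\psi(\eta_s)$, up to a term free of $\eta_s$, with $\psi$ convex. We observe $Y_s=(z_s,U_s)$.

**Theorem 4.** *These models satisfy (A1)–(A3), and every interior parameter is regular. Hence the conclusions of Theorem 2 hold at every interior $\theta_0$ satisfying (A4).*

Appendix E verifies (A1)–(A3) for both classes of models. Appendix F proves the assertions about regularity.

## 5 An illustration: exceptional parameters

The regularity condition cannot be removed from Theorem 2. Our example uses the sign symmetry exploited by Rebeschini and van Handel (2015).

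Let $X_s=\pm1$ be independent with probabilities proportional to $e^{\theta X_s}$, where $\theta\in[-1,1]$. Independently, let the $U_s$ be i.i.d. $\mathrm N(\theta,1)$. With $e_1,\dots,e_d$ the coordinate vectors, we observe
$$Y_s=(U_s,\;X_sX_{s+e_1},\dots,X_sX_{s+e_d}).$$
This model belongs to Section 4.1 with $V=\{0,e_1,\dots,e_d\}$, and the $U_s$ ensure (A4) at every parameter.

The data determine $X$ on $\Lambda+V$ up to one global sign. The likelihood ratio against $\theta_0=0$ is therefore
$$\exp\Big(\theta\sum_{s\in\Lambda}U_s-\frac{n\theta^2}2\Big)\,\frac{\cosh\big(\theta\sum_{s\in\Lambda+V}X_s\big)}{(\cosh\theta)^{|\Lambda+V|}}.$$
The score at zero is $\sum_sU_s$, so $\mathcal I(0)=1$. However, $Z_n(u)$ converges in law, uniformly on compact sets, to
$$e^{u\xi-u^2}\cosh(u\zeta),$$
where $\xi$ and $\zeta$ are independent standard normal variables. Its logarithm is not quadratic, so (5) fails.

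Part (b) fails as well. The tail bound (13) below does not use regularity, so $\sqrt n\,\hat\theta_n$ is tight. Each of its limits in law is a maximizer $\hat u$ of the limiting likelihood, and thus satisfies $2\hat u=\xi+\zeta\tanh(\hat u\zeta)$. Consequently,
$$E\hat u^2\le\tfrac14E(|\xi|+|\zeta|)^2=\tfrac12+\tfrac1\pi<1=\mathcal I(0)^{-1}.$$

## 6 Summary and conclusions

Likelihoods of separated blocks, a simple case of nearest-neighbor likelihoods, explain the behavior of the exact likelihood. Under mixing and moment conditions that pass from the latent field to the data, their scores approximate the exact score at every parameter. This yields efficiency of the MLE and normality of the posterior at almost every parameter. The conclusion holds at every identifiable interior parameter in the standard Poisson, logistic and high-temperature Ising models.

Our argument uses stationarity, a growing lattice and rapid mixing. It does not cover fixed-domain sampling or critical latent fields, and it gives no general rate in (4). We also leave open whether hidden Potts models with three or more colors and distinct Gaussian emission laws can have exceptional parameters.

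## Appendix

Constants $C$ and $c$ may change from line to line.

### A Properties of scores and mixing

**Scores.** Let $A$ be a cube. The map $\theta\mapsto p_\theta$ is continuous in $L^1(\nu_A)$, by Scheffé's lemma. For every measurable set $E$,
$$\int_E|S_A|^2p_\theta\,d\nu_A\le\|S_A\|_4^2\,P_\theta(E)^{1/2}.$$
By (A1), (A2) and Vitali's theorem, $\theta\mapsto S_A\sqrt{p_\theta}$ is therefore continuous in $L^2(\nu_A)$. Thus each $J_N$ is continuous, and $p_\theta$ is continuously differentiable in $L^1(\nu_A)$. Differentiability in $L^1$ passes to marginals. Hence, for finite $A\subset B$ and bounded $F$,
$$\nabla E_\theta F(Y_A)=E_\theta[F(Y_A)S_A],\qquad E_\theta S_A=0,\qquad E_\theta[S_B\mid Y_A]=S_A.\tag{7}$$

**Covariances.** Davydov's inequality (Doukhan 1994, Section 1.2) states that
$$|\operatorname{Cov}(F(Y_A),G(Y_B))|\le C\alpha_\theta(A,B)^{1/2}\|F\|_4\|G\|_4.$$
For bounded variables the bound is $C\alpha_\theta(A,B)\|F\|_\infty\|G\|_\infty$.

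Cores whose tiles are $r\ge1$ grid steps apart are at distance at least $r\sqrt\ell$. Taking $k$ large in (A3) gives
$$\sum_{i'\ne i}\alpha_\theta(\Gamma_i,\Gamma_{i'})^{1/2}\le C\ell^{\kappa d}\sum_{r\ge1}r^{d-1}(r\sqrt\ell)^{-k/2}\le C\ell^{-1/2}.$$
So, if the $F_i$ are centered functions of $Y_{\Gamma_i}$ with $\|F_i\|_4\le C\ell^{d/2}$, then
$$E_\theta\Big|\sum_iF_i\Big|^2=\sum_iE_\theta|F_i|^2+O(n\ell^{-1/2}).\tag{8}$$

**Moments.** Let $h$ be a bounded function of finitely many coordinates, with translates $h_s$. For every finite set $D$ and every $q$,
$$\Big\|\sum_{s\in D}(h_s-E_\theta h)\Big\|_q\le C|D|^{1/2},\tag{9}$$
where $C$ depends on $h$ only through its bound and its support.

To prove this, consider the joint cumulant of $h_{s_1},\dots,h_{s_a}$, and let $R=\max_i|s_i-s_1|$. The ordered distances $|s_i-s_1|$ contain a gap of length at least $R/a$. For large $R$, some cube of side $O(R)$ about $s_1$ therefore contains the supports of a nonempty proper subfamily, and lies at distance at least $R/a-C$ from the other supports.

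A joint cumulant is a polynomial in mixed moments, and it vanishes when the variables split into two independent groups. By (A3), this one is thus $O(R^{-k})$ for every $k$. Summing shows that each cumulant of $\sum_{s\in D}h_s$ is $O(|D|)$. The moment–cumulant formula gives (9).

### B Convergence of the information and the nearest-neighbor score

We prove Theorem 1. By (7), $E_\theta[S_\Lambda'T]=K\ell^dj_\ell$. By (8) and (A2), $E_\theta|T|^2=K\ell^dj_\ell+O(n\ell^{-1/2})$. Expanding the square gives (2). Note also that
$$0\le1-K\ell^d/n\le C(\ell^{-1/2}+\ell/N).$$

The left side of (2) is nonnegative and $j_\ell$ is bounded, so
$$\liminf_Nj_N(\theta)\ge j_\ell(\theta)-C\ell^{-1/2}.$$
Taking the upper limit in $\ell$ shows that $j=\lim j_N$ exists and equals $\sup_\ell(j_\ell-C\ell^{-1/2})$. It is therefore lower semicontinuous. Substituting $j_N\le j+CN^{-1/2}$ in (2) gives (3). The same argument applies to $a'S_\Lambda$ for each $a\in\mathbb R^m$, so $J_N/n$ converges by polarization.

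For the central limit theorem, take $\ell=\lfloor\sqrt N\rfloor$. By (3), $n^{-1/2}(S_\Lambda-T)\to0$ in $L^2$. Remove one core at a time and apply the covariance inequality for bounded variables. The characteristic function of $T$ then differs from the product of those of its summands by at most $C_kKn^{2\kappa}\ell^{-k/2}$, which tends to zero for large $k$. For independent copies of the summands, we have $KJ_\ell/n\to\mathcal I$ and $KE|S_{\Gamma_1}|^4/n^2\to0$. Lyapunov's theorem gives the normal limit.

It remains to prove (4). Let $\Lambda^i$ be the cube of $3^d$ tiles centered at $B_i$, extending the grid beyond $\Lambda$ if necessary. Let $T^i$ be the sum of its core scores. Applying (2) with $N=3L$ gives $\|S_{\Lambda^i}-T^i\|_2=o(\ell^{d/2})$ as $\ell\to\infty$.

Let $A$ be a union of tiles in $\Lambda^i$. A core $\Gamma$ outside $A$ is at distance at least $\sqrt\ell$ from $A$. Davydov's inequality gives
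$$\|E[S_\Gamma\mid Y_A]\|_2^2=E\big[S_\Gamma'E[S_\Gamma\mid Y_A]\big]=o(\ell^d).$$
Conditioning $S_{\Lambda^i}-T^i$ on $Y_A$ and using (7), we obtain
$$\Big\|S_A-\sum_{\Gamma\subset A}S_\Gamma\Big\|_2=o(\ell^{d/2}).$$

Hence $F_i=S_{B_i\cup\mathcal N_i}-S_{\mathcal N_i}-S_{\Gamma_i}$ has $\|F_i\|_2=o(\ell^{d/2})$, uniformly in $i$. It is a centered function of $Y_{\Lambda^i}$, and $\|F_i\|_4\le C\ell^{d/2}$. Bound the covariance of $F_i$ and $F_{i'}$ by Cauchy–Schwarz when their tiles are at most three steps apart, and by Davydov's inequality otherwise. This gives $E|\tilde S-T|^2=K\cdot o(\ell^d)$, uniformly in $N$. Together with (3), it proves (4). ∎

### C Local asymptotic normality

We prove (5) for a fixed $u$. Uniformity is established in Appendix D.

**Choice of a path.** Put
$$a_n(x)=\int_0^1|j(\theta_0+tx/\sqrt n)-j(\theta_0)|\,dt.$$
By regularity, Fubini's theorem and bounded convergence, $a_n\to0$ in $L^1$ on every ball. Averaging over balls about $u$ that shrink sufficiently slowly, we find $u_n\to u$ with $a_n(u_n)\to0$. Set $\theta_t=\theta_0+tu_n/\sqrt n$, and write $E_t$ for expectation under $\theta_t$.

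**The score along the path.** Fix $\ell$ and a core $\Gamma$. Truncating and recentering $S_\Gamma(\theta_0)$ gives a bounded function $\varphi(Y_\Gamma)$ such that, under $\theta_0$,
$$E_0\varphi=0,\qquad\|S_\Gamma-\varphi\|_2\le1,\qquad\|\varphi\|_4\le2\|S_\Gamma\|_4.$$
Define
$$W=n^{-1/2}\sum_iu_n'\varphi(Y_{\Gamma_i}),\qquad v=u'\mathcal Iu,\qquad r_t=n^{-1/2}u_n'S_\Lambda(\theta_t)-W+tv.$$
We claim that
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\Big\{E_0r_0^2+\int_0^1E_tr_t^2\,dt\Big\}=0.\tag{10}$$
To see this, write $r_t$ as the sum of three terms:
$$\frac{u_n'(S_\Lambda-T)(\theta_t)}{\sqrt n},\qquad\frac1{\sqrt n}\sum_iu_n'\{S_{\Gamma_i}(\theta_t)-\varphi(Y_{\Gamma_i})+E_t\varphi\},\qquad tv-\frac K{\sqrt n}u_n'E_t\varphi.$$

For the first term, use (3), the continuity of $j_\ell$, and $a_n(u_n)\to0$. Its mean square, whether integrated over $t$ or taken at $t=0$, has upper limit at most
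$$|u|^2\{j(\theta_0)-j_\ell(\theta_0)+C\ell^{-1/2}\}.$$

For the second term, the continuity statements in Appendix A and the boundedness of $\varphi$ give, uniformly in $t$,
$$E_t|S_\Gamma(\theta_t)-\varphi|^2\to E_0|S_\Gamma(\theta_0)-\varphi|^2,\qquad E_t|\varphi|^4\to E_0|\varphi|^4.$$
By (8), its mean square has upper limit at most $C|u|^2\ell^{-1/2}$.

The third term is deterministic. By (7), it converges uniformly in $t$ to $t\{v-L^{-d}u'E_0[\varphi S_\Gamma']u\}$. Here $E_0[\varphi S_\Gamma']=J_\ell(\theta_0)+O(\ell^{d/2})$, so this limit vanishes as $\ell\to\infty$. This proves (10).

**Integration.** Each $r_t$ is controlled under its own law, so we integrate at the level of square roots of densities. Let $\omega_t=\exp(-tW/2+t^2v/4)$. Pointwise in the data,
$$\frac d{dt}\big(\omega_t\sqrt{p_{\theta_t}}\big)=\tfrac12\,r_t\,\omega_t\sqrt{p_{\theta_t}}.$$
The event $\{|W|\le M\}$ does not depend on $t$, and on it $\omega_t\le e^{M/2+v/4}$. Minkowski's inequality in $L^2(\nu_\Lambda)$ yields
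$$E_0\Big[\big(\omega_1Z_n(u_n)^{1/2}-1\big)^2\,1_{\{|W|\le M\}}\Big]\le\tfrac14e^{M+v/2}\int_0^1E_tr_t^2\,dt.\tag{11}$$

Since $W=u_n'\Delta_n-r_0$, we have $\limsup_NP_{\theta_0}(|W|>M)\le C/M^2$ for all large $\ell$. Moreover,
$$2\log\big(\omega_1Z_n(u_n)^{1/2}\big)=\log Z_n(u_n)-u_n'\Delta_n+v/2+r_0.$$
Let $N\to\infty$, then $\ell\to\infty$, then $M\to\infty$. By (10) and (11),
$$\log Z_n(u_n)=u'\Delta_n-v/2+o_P(1).$$

Finally, integrating $\nabla\sqrt{p_\theta}$ along a segment and using (A2) gives
$$\|Z_n(u)^{1/2}-Z_n(u_n)^{1/2}\|_2\le C|u-u_n|.$$
Since $\log Z_n(u_n)$ is tight, we may replace $u_n$ by $u$. ∎

### D The global maximizer and the posterior

We complete the proof of Theorem 2.

**A separating statistic.** There is a bounded vector-valued function $h$ of finitely many coordinates such that
$$|E_\theta h-E_{\theta_0}h|\ge c|\theta-\theta_0|\qquad\text{for all }\theta\in\Theta.\tag{12}$$
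First take the score at $\theta_0$ of a cube with nonsingular information, truncated at a high level. By (7), its expectation has a nonsingular Jacobian at $\theta_0$, which gives (12) near $\theta_0$. Every other $\theta$ is distinguished from $\theta_0$ by a cylinder event. By continuity and compactness, appending finitely many indicators gives (12) on all of $\Theta$.

Let $H_n$ be the average of the translates of $h$ supported in $\Lambda$. By (9), $\|H_n-E_\theta h\|_q\le C_qn^{-1/2}$. For $a\in\mathbb R^m$, (7) and (12) give
$$c|a|\le\big|E_{\theta_0}[(H_n-E_{\theta_0}h)S_\Lambda'a]\big|\le C(a'J_Na/n)^{1/2}.$$
Thus $\mathcal I$ is positive definite.

**Tails.** For $R\ge1$, let $G_R=\{\sqrt n|H_n-E_{\theta_0}h|\le cR/2\}$, with $c$ from (12). By (9) and (12), for every $k$,
$$P_{\theta_0}(G_R^c)\le C_kR^{-2k},\qquad P_{\theta_0+u/\sqrt n}(G_R)\le C_k|u|^{-2k}\quad\text{for }|u|\ge R.$$

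For large $n$, partition $\sqrt n(\Theta-\theta_0)$ into cubes $Q$ with sides between 1 and 2. Fix $q>m$. Sobolev's inequality, applied to $Z_n^{1/q}$, gives
$$\sup_QZ_n\le C\int_QZ_n(u)\Big\{1+\big|n^{-1/2}S_\Lambda(\theta_0+u/\sqrt n)\big|^q\Big\}\,du.$$
Multiply by $1_{G_R}$ and take expectations under $\theta_0$. The factor $Z_n(u)$ changes the law to $P_{\theta_0+u/\sqrt n}$. By Cauchy–Schwarz and (A2), the expected integrand is at most $C|u|^{-k}$ when $|u|\ge R$. Summing over cubes, for $k>m$,
$$E_{\theta_0}\Big[1_{G_R}\sup_{|u|\ge R+2\sqrt m}Z_n(u)\Big]\le C_kR^{m-k}.$$
Since $Z_n\ge1$ at its maximizer,
$$P_{\theta_0}\big(\sqrt n|\hat\theta_n-\theta_0|\ge R+2\sqrt m\big)\le C_kR^{m-k}.\tag{13}$$

**Conclusion.** On any fixed ball, the $W^{1,q}$ norm of $Z_n^{1/q}$ has bounded $q$th moment, by (A2). Morrey's inequality makes these random functions tight in the uniform norm. The pointwise expansion of Appendix C therefore holds uniformly on compact sets, which is (a).

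The quadratic in (5) is strictly concave, with maximizer $\mathcal I^{-1}\Delta_n$. Together with (13), this gives the expansion in (b). Theorem 1 gives the normal limit, and (13) gives convergence of all moments.

For (c), let $\pi$ be the prior density. The posterior density of $u$ is proportional to $Z_n(u)\pi(\theta_0+u/\sqrt n)$. On compact sets, (a) gives its Gaussian form. Outside them, we have
$$E_{\theta_0}\Big[1_{G_R}\int_{|u|\ge R}Z_n(u)\,du\Big]\le C_kR^{m-2k}.$$
The unnormalized posterior thus differs from $\pi(\theta_0)\exp(u'\Delta_n-u'\mathcal Iu/2)$ by $o_P(1)$ in $L^1(du)$. Normalizing and using (b) proves (c). ∎

### E Scores of hierarchical models

For each model in Section 4 we construct a centered field $g_s$, jointly stationary with $Y$, such that
$$S_\Lambda=\sum_{s\in\mathbb Z^d}E[g_s\mid Y_\Lambda],\qquad\Big\|\sum_{s\in D}g_s\Big\|_q\le C_q|D|^{1/2}\tag{14}$$
for all finite $D$, and
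$$\|E[g_s\mid Y_\Lambda]\|_q\le C_{k,q}|\Lambda|\operatorname{dist}(s,\Lambda)^{-k}\qquad\text{for }s\notin\Lambda.\tag{15}$$

These bounds imply (A2). Let $\Lambda^-$ consist of the sites at distance more than $\sqrt N$ from the complement of $\Lambda$. There are $O(N^{d-1/2})$ sites outside $\Lambda^-$ and within $\sqrt N$ of $\Lambda$. Apply (14) to them, and (15) to the more distant sites. In every $L^q$, uniformly in $\theta$,
$$S_\Lambda=\sum_{s\in\Lambda^-}E[g_s\mid Y_\Lambda]+O(N^{d/2-1/4}).\tag{16}$$
The remaining sum is $O(\sqrt n)$ by (14) and the conditional Jensen inequality.

**Hidden Markov random fields.** By (6) and stationarity, $X$ satisfies (A3). Conditional independence passes this property to $Y$.

For a cylinder event $E$, differentiation in finite volume gives
$$\nabla\mu_{\theta,M}(E)=\sum_s\operatorname{Cov}_{\mu_{\theta,M}}\big(1_E,\nabla\Phi_\theta(X_{s+V})\big).$$
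By (6), the terms are bounded by $C_Ee^{-c|s|}$. So $\mu_\theta(E)$ is Lipschitz in $\theta$. Integrating along segments and using dominated convergence extends the formula to $\mu_\theta$. The resulting series consists of continuous functions and converges uniformly, so $\mu_\theta(E)$ is continuously differentiable.

Every finite configuration of $X$ has positive probability. Hence $p_\theta(y_A)$ is a finite sum of continuously differentiable terms, and it is positive on a set that does not depend on $\theta$. This proves (A1).

Now take
$$g_s=\nabla\Phi_\theta(X_{s+V})-E\nabla\Phi_\theta(X_V)+\nabla\log f_\theta(Y_s\mid X_{s+V}).$$
The observed score is the conditional expectation of the score of $(X_{\Lambda+V},Y_\Lambda)$. For $s\notin\Lambda$, the last term of $g_s$ has conditional mean zero given $Y_\Lambda$. This gives the identity in (14).

The bound in (14) follows from (9), applied to $X$, and from the Marcinkiewicz–Zygmund inequality for the emission scores, which are independent and centered given $X$. Finally, a bounded centered function of $X_{s+V}$ has conditional expectation given $X_{\Lambda+V}$ of $L^1$ norm $O(|\Lambda|e^{-c\operatorname{dist}(s,\Lambda)})$, by (6). Interpolation with the supremum norm gives (15).

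**Spatial generalized linear mixed models.** Condition (A1) follows by dominated convergence, because the first-stage probabilities and their derivatives grow at most exponentially in $w$.

Let $\Sigma$ be the covariance operator of $w$ on $\ell^2(\mathbb Z^d)$, so that $cI\le\Sigma\le CI$. For Gaussian vectors, the mixing coefficient is at most the largest canonical correlation (Doukhan 1994, Section 2.1). That correlation is at most $C\|\Sigma_{AB}\|$, which proves (A3).

Fix a coordinate of $\theta$ and denote its derivative by a dot. The operator $\Omega=\Sigma^{-1}\dot\Sigma\Sigma^{-1}$ is a convolution with a smooth symbol, so its kernel decays faster than every power. Define the corresponding coordinate of $g_s$ as
$$\tfrac12\big\{w_s(\Omega w)_s-E[w_s(\Omega w)_s]\big\}+z_s'\dot b\,\{U_s-\psi'(\eta_s)\}.$$

Let $\hat w=E[w\mid w_\Lambda]=\Sigma_{\cdot\Lambda}\Sigma_{\Lambda\Lambda}^{-1}w_\Lambda$. Given $w_\Lambda$, the first term has conditional expectation $\frac12\hat w_s(\Omega\hat w)_s$ minus its mean. These sum to the centered version of
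$$\tfrac12\hat w'\Omega\hat w=\tfrac12w_\Lambda'\Sigma_{\Lambda\Lambda}^{-1}\dot\Sigma_{\Lambda\Lambda}\Sigma_{\Lambda\Lambda}^{-1}w_\Lambda,$$
which is the score of $w_\Lambda$. This proves the identity in (14).

Summed over $D$, the first terms form a centered Gaussian quadratic form with Hilbert–Schmidt norm $O(|D|^{1/2})$. All its $L^q$ norms have this order. The second terms are conditionally independent and centered, with bounded moments. This proves the bound in (14). Finally, (15) follows from Hölder's inequality and
$$\|\hat w_s\|_{2q}\le C|\Lambda|^{1/2}\max_{t\in\Lambda}|c_\theta(s-t)|,\qquad\|(\Omega\hat w)_s\|_{2q}\le C.\qquad∎$$

### F Continuity of the information

Suppose that, for every $k$, uniformly in $\theta$ and in finite sets $A\supset D_r$,
$$\|E[g_0\mid Y_A]-E[g_0\mid Y_{D_r}]\|_2\le C_kr^{-k}.\tag{17}$$
We show first that $j$ is then continuous, so that every interior point is regular.

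By martingale convergence, (17) also holds for $A=\mathbb Z^d$. Put $\hat g_s=E[g_s\mid Y]$. Equations (16) and (17) give
$$S_\Lambda=\sum_{s\in\Lambda^-}\hat g_s+o(\sqrt n)$$
in $L^2$, uniformly in $\theta$. Approximate $\hat g_0$ and $\hat g_s$ using cubes of radius $|s|/3$, and apply Davydov's inequality. This gives $|E[\hat g_0'\hat g_s]|\le C_k(1+|s|)^{-k}$. Hence $j_N\to\sum_sE[\hat g_0'\hat g_s]$ uniformly in $\theta$. Each $j_N$ is continuous, and therefore so is $j$.

It remains to verify (17) in the two cases.

**The Ising model.** Ding et al. (2023) prove the following for ferromagnetic Ising models with arbitrary site-dependent external fields. The difference between the mean spins at a site under plus and minus boundary conditions is at most its value at zero field. For $\beta<\beta_c$, that value decays exponentially in the distance to the boundary, by the result quoted in Section 4.1.

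By monotone coupling, any two boundary conditions on $D_r$ thus give laws whose total variation distance on $B\subset D_r$ is at most $C|B|e^{-c\operatorname{dist}(B,D_r^c)}$, whatever the fields. In particular, (6) holds.

Given either $Y_A$ or $Y_{D_r}$, the law of $X$ on $D_r$ is a mixture over boundary conditions of the same Ising model, whose fields are determined by $Y_{D_r}$. Given $Y_A$, we can therefore couple draws $X$ and $X^*$ from these two laws so that they disagree on $V$ with probability at most $Ce^{-cr}$. Both $(X_V,Y_0)$ and $(X^*_V,Y_0)$ have their true joint law. Hölder's inequality bounds the left side of (17) by $2\|g_0\|_4(Ce^{-cr})^{1/4}$. This completes the proof of Theorem 3.

**Poisson and logistic regression.** Take a finite cube $D\supset A$, and restrict the sum defining $(\Omega w)_0$ to $D$. Our bounds will not depend on $D$, so we may let $D\uparrow\mathbb Z^d$ at the end.

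Let $\rho$ be the diagonal matrix with entries $\rho_s=(1+\delta|s|)^{-k}$, where $k>d$ and $\delta\le1$. We have
$$|\rho_s/\rho_t-1|\le C_k\delta(1+|s-t|)^k.$$
Schur's test gives $\|\rho\Sigma_{DD}\rho^{-1}-\Sigma_{DD}\|\le C_k\delta$. Fix $\delta$ small. Then $\rho\Sigma_{DD}\rho^{-1}$ is bounded and its symmetric part is uniformly positive definite, and the same holds for its inverse. Thus
$$x'\rho^2\Sigma_{DD}^{-1}x\ge c|\rho x|^2\qquad\text{for all }x.\tag{18}$$

Given $Y_A$, run Langevin diffusions $w(\tau)$ and $w^*(\tau)$ for the laws of $w_D$ given $Y_A$ and given $Y_{D_r}$, respectively. Both laws are smooth and strongly log-concave. Start each diffusion in its stationary law, and drive both with the same Brownian motion.

Put $x=w-w^*$, and note that the Brownian terms cancel. By convexity of $\psi$, the first-stage terms at sites of $D_r$ make nonpositive contributions to the derivative of $|\rho x|^2$. By (18) and Young's inequality,
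$$\frac d{d\tau}|\rho x|^2\le-c|\rho x|^2+C\sum_{s\in A\setminus D_r}\rho_s^2\{U_s-\psi'(z_s'b+w_s)\}^2.$$
At every time, $(w,Y_A)$ and $(w^*,Y_{D_r})$ have their true joint laws. Taking expectations, including over the data, gives
$$\limsup_{\tau\to\infty}E|\rho x(\tau)|^2\le C\sum_{s\notin D_r}\rho_s^2\le C_kr^{d-2k}.$$

Rapid decay of the kernel of $\Omega$ implies $|x_0|+|(\Omega x)_0|\le C_k|\rho x|$. Also,
$$|\psi'(\eta)-\psi'(\eta^*)|\le C|\eta-\eta^*|(1+e^\eta+e^{\eta^*}).$$
By Cauchy–Schwarz,
$$\limsup_{\tau\to\infty}E|g_0(w,Y_0)-g_0(w^*,Y_0)|\le C_kr^{d/2-k}.$$
This bounds the difference in (17) in $L^1$. That difference is also bounded in $L^3$, and $\|F\|_2\le\|F\|_1^{1/4}\|F\|_3^{3/4}$. Since $k$ is arbitrary, (17) follows. This completes the proof of Theorem 4. ∎

## References

Bickel, P. J., and Ritov, Y. (1996), "Inference in Hidden Markov Models I: Local Asymptotic Normality in the Stationary Case," *Bernoulli*, 2.

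Bickel, P. J., Ritov, Y., and Rydén, T. (1998), "Asymptotic Normality of the Maximum-Likelihood Estimator for General Hidden Markov Models," *Annals of Statistics*, 26.

Comets, F., and Gidas, B. (1992), "Parameter Estimation for Gibbs Distributions from Partially Observed Data," *Annals of Applied Probability*, 2.

Datta, A., Banerjee, S., Finley, A. O., and Gelfand, A. E. (2016), "Hierarchical Nearest-Neighbor Gaussian Process Models for Large Geostatistical Datasets," *Journal of the American Statistical Association*, 111; arXiv:1406.7343.

Diggle, P. J., Tawn, J. A., and Moyeed, R. A. (1998), "Model-Based Geostatistics," *Applied Statistics*, 47.

Ding, J., Song, J., and Sun, R. (2023), "A New Correlation Inequality for Ising Models with External Fields," *Probability Theory and Related Fields*, 186.

Douc, R., Moulines, E., and Rydén, T. (2004), "Asymptotic Properties of the Maximum Likelihood Estimator in Autoregressive Models with Markov Regime," *Annals of Statistics*, 32.

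Doukhan, P. (1994), *Mixing: Properties and Examples*, Springer.

Duminil-Copin, H., Raoufi, A., and Tassion, V. (2019), "Sharp Phase Transition for the Random-Cluster and Potts Models via Decision Trees," *Annals of Mathematics*, 189.

Geman, S., and Geman, D. (1984), "Stochastic Relaxation, Gibbs Distributions, and the Bayesian Restoration of Images," *IEEE Transactions on Pattern Analysis and Machine Intelligence*, 6.

Guyon, X. (1995), *Random Fields on a Network*, Springer.

Heagerty, P. J., and Lele, S. R. (1998), "A Composite Likelihood Approach to Binary Spatial Data," *Journal of the American Statistical Association*, 93.

Ibragimov, I. A., and Has'minskii, R. Z. (1981), *Statistical Estimation: Asymptotic Theory*, Springer.

Kagan, A., and Landsman, Z. (1997), "Statistical Meaning of Carlen's Superadditivity of the Fisher Information," *Statistics and Probability Letters*, 32.

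Kang, M., Schäfer, F., Guinness, J., and Katzfuss, M. (2024), "Asymptotic Properties of Vecchia Approximation for Gaussian Processes," arXiv:2401.15813.

Le Cam, L., and Yang, G. L. (1988), "On the Preservation of Local Asymptotic Normality under Information Loss," *Annals of Statistics*, 16.

Mardia, K. V., and Marshall, R. J. (1984), "Maximum Likelihood Estimation of Models for Residual Covariance in Spatial Regression," *Biometrika*, 71.

Newman, C. M. (1980), "Normal Fluctuations and the FKG Inequalities," *Communications in Mathematical Physics*, 74.

Rebeschini, P., and van Handel, R. (2015), "Phase Transitions in Nonlinear Filtering," *Electronic Journal of Probability*, 20.

Rydén, T. (1994), "Consistent and Asymptotically Normal Parameter Estimates for Hidden Markov Models," *Annals of Statistics*, 22.

Simas, A. B., and Wallin, J. (2026), "Local Asymptotic Normality for Spectral-Tail Likelihoods under Fixed-Domain Sampling," arXiv:2610.09105.

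Stein, M. L., Chi, Z., and Welty, L. J. (2004), "Approximating Likelihoods for Large Spatial Data Sets," *Journal of the Royal Statistical Society B*, 66.

Varin, C., Høst, G., and Skare, Ø. (2005), "Pairwise Likelihood Inference in Spatial Generalized Linear Mixed Models," *Computational Statistics and Data Analysis*, 49.

Vecchia, A. V. (1988), "Estimation and Model Identification for Continuous Spatial Processes," *Journal of the Royal Statistical Society B*, 50.

Younes, L. (1989), "Parametric Inference for Imperfectly Observed Gibbsian Fields," *Probability Theory and Related Fields*, 82.
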